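\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bx}{\mathbf{x}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The sum-product conjecture in function fields]{The sum-product conjecture holds in function fields of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of $\F_q(t)$. We prove that
$\max\{|A+A|,|AA|\}\gg_{\epsilon,q}|A|^{2-\epsilon}$ for every $\epsilon>0$,
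which is the Erd\H{o}s--Szemer\'edi conjecture for this field. We also prove
the conjecture for $h$-fold sums and products, with exponent $h-\epsilon$.
Both hold in every global function field, with a constant that decays at most
exponentially in the genus. The counterexamples of Bloom, Sawin, Schildkraut
and Zhelezov show that exponential decay is necessary.
\end{abstract}
\maketitle

\section{Introduction}

For a non-empty finite subset $A$ of a ring and an integer $h\geq2$, write
\[hA=\{a_1+\cdots+a_h:a_i\in A\}\quad\text{and}\quad
A^{(h)}=\{a_1\cdots a_h:a_i\in A\}.\]
Erd\H{o}s and Szemer\'edi \cite{ErSz} conjectured that
\begin{equation}\label{eq:conj}
\max\{|hA|,|A^{(h)}|\}\gg_{h,\epsilon}|A|^{h-\epsilon}
\end{equation}
for sets of integers. The case $h=2$ is the sum-product conjecture. In this
paper we prove \eqref{eq:conj} with $\F_q[t]$ in place of the integers.

Over the reals, the exponent $5/4$ for $h=2$ is due to Elekes \cite{El} and
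$4/3$ to Solymosi \cite{So}. A series of refinements has reached $1.3387$; see
Jia and Shen \cite{JiSh}. Over the integers, Bourgain and Chang \cite{BoCh}
showed that the exponent tends to infinity with $h$, and Croot and Hart
\cite{CrHa} did the same for $\mathbb{C}[t]$.

Less is known in fixed positive characteristic. Bloom and Jones \cite{BlJo}
obtained the exponent $6/5$ for $h=2$ in $\F_q(\!(t^{-1})\!)$, and hence in
every global function field, and conjectured that the truth is $2$. To our
knowledge $6/5$ is still the best published exponent for arbitrary subsets of
$\F_q[t]$. Bays and Martin \cite{BaMa} proved incidence bounds with a power
saving in these fields. The Szemer\'edi--Trotter theorem of Lewko \cite{Le}
gives larger sum-product exponents, but for sets that are small in terms of
the characteristic.

Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently disproved the
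sum-product conjecture in both $\mathbb{R}$ and $\F_q(\!(t^{-1})\!)$. Their
sets lie in number fields of degree about $\log|A|$ and in function fields of
genus about $\log|A|$. This leaves the question of what happens in a fixed
global field. We answer it in positive characteristic.

\begin{theorem}\label{thm:main}
For every prime $p$, integer $h\geq2$ and $\epsilon\in(0,1)$ there is $c>0$
with the following property. If $K$ is a global function field of
characteristic $p$, with genus $g$ and constant field $\F_q$, then every
non-empty finite $A\subset K$ satisfies
\[\max\{|hA|,|A^{(h)}|\}\geq c^{g+1}(|A|/q)^{h-\epsilon}.\]
\end{theorem}

\begin{corollary}
Every finite $A\subset\F_q(t)$ satisfies
\[\max\{|A+A|,|AA|\}\gg_{\epsilon,q}|A|^{2-\epsilon}.\]
\end{corollary}

The exponent $h$ cannot be increased, and the set $A=\F_q$ shows that $q$ must
appear. The examples of \cite{BSSZ} show that $c^{g+1}$ cannot be replaced by
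$e^{-o(g)}$. Thus, for fixed $q$, genus of order $\log|A|$ is both necessary
and sufficient for counterexamples to occur.

Theorem~\ref{thm:main} follows from an asymmetric statement, which allows the
constant field to be infinite.

\begin{theorem}\label{thm:asym}
For every prime $p$ and $\epsilon\in(0,1)$ there is $c>0$ with the following
property. Let $K$ be a function field in one variable, of genus $g$, over an
algebraically closed field $k$ of characteristic $p$. Let $A,C\subset K^*$ and
$B\subset K$ be finite and non-empty, and suppose that no two elements of $A$
have ratio in $k$. Then
\[\max\left\{\frac{|A+B|}{|B|},\frac{|AC|}{|C|}\right\}
\geq c^{g+1}\frac{|A|}{(|A||B||C|)^{\epsilon}}.\]
\end{theorem}

\begin{corollary}\label{cor:fg}
The bound \eqref{eq:conj} holds in every finitely generated field of positive
characteristic, with a constant depending also on the field.
\end{corollary}

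The proof uses a compactness argument and gives no explicit value of $c$. It
also depends on differentiation, and so does not apply to the integers.

Several ideas come from elsewhere. We start from the configuration of points
and lines of Elekes \cite{El}. Passing to an optimiser of an entropy
functional is in the spirit of Gowers, Green, Manners and Tao \cite{GGMT}.
Lemma~\ref{lem:interp} is a multiplicative form of the `hidden derivative'
interpolation introduced for Reed--Solomon codes by Brakensiek, Chen,
Putterman, Zhang and Zheng \cite{BCPZZ}. Lemma~\ref{lem:span} adapts the
classical argument that the fibres of a Gauss map are linear (see
\cite{GrHa}). Frobenius powers are used for list decoding in \cite{GuXi} in a
way related to Lemma~\ref{lem:frob}. The final descent uses the logarithmic
derivative as in Mason's theorem \cite{Ma}. Apart from standard facts about
entropy, curves and ultraproducts, we prove everything that we use.

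The next section sets up the tools that we need from function fields and
outlines the argument.

\section{Function fields}\label{sec:ff}

Until the final deductions, $k$ and $K$ are as in Theorem~\ref{thm:asym}. For
a place $s$ of $K$ let $v_s$ be the normalised valuation, and for $e\geq1$ put
\[U_s^e=\{x\in K^*:v_s(x-1)\geq e\}.\]
A coset of $U_s^1$ records the leading term of an element at $s$. We write
$L(\fF)$ for the Riemann--Roch space of a divisor $\fF$, and $\fF_s$ for the
coefficient of $s$ in $\fF$. If $P$ is a power of $p$ then $K^P$ is the
subfield of $P$-th powers.

We shall argue by contradiction along a sequence of counterexamples. All
objects, including $K$, therefore depend on a suppressed index unless they are
called \emph{fixed}. The prime $p$ is fixed. We choose a non-principal
ultrafilter on the indices and take all limits along it, and assertions are
made for almost all indices. Constants implied by $O(\cdot)$ and $\ll$ are
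fixed. In particular they never depend on a place.

Choose $t\in K\setminus k$ of least degree. Its degree is at most $g+1$, and
it is not a $p$-th power. Hence $1,t,\ldots,t^{P-1}$ is a basis for $K$ over
$K^P$. The Hasse derivatives $D_j$ are defined by the $k$-embedding
$x\mapsto\sum_j(D_jx)\tau^j$ of $K$ in $K[[\tau]]$ that sends $t$ to $t+\tau$.
For $j<P$ the map $D_j$ is $K^P$-linear. Put
\[u_j(x)=D_jx/x.\]
The series $\sum_ju_j(x)\tau^j$ is multiplicative in $x$. We give $u_j$
\emph{weight} $j$, and the weight of a polynomial is the largest weight of its
monomials.

Call $s$ \emph{good} if $t$ is regular at $s$ and $t-t(s)$ is a local
parameter, and \emph{bad} otherwise. At a good place each $D_j$ preserves the
valuation ring.

\begin{lemma}\label{lem:deriv}
There are integers $b_s\geq1$, equal to $1$ at good places and with sum
$O(g+1)$ over the bad places, such that $v_s(D_jx)\geq v_s(x)-jb_s$ for all
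$x$ and $j$.
\end{lemma}

\begin{proof}
This is clear at good places. At a bad place let $T$ be a local parameter, and
put $m=\max\{0,-v_s(t)\}$ and $r=1+v_s(dt)\geq-m$. Substituting $T(1+Y)$ for
$T$ in $x$ gives a series in $Y$ whose coefficients have valuation at least
$v_s(x)$. The embedding above is obtained by solving
\[\tau=t(T(1+Y))-t(T)=\sum_{i\geq1}t_iY^i\]
for $Y$. Here $v_s(t_1)=r$ and $v_s(t_i)\geq-m$. Putting $Y=T^{r+m}Y'$ and
$\tau=t_1T^{r+m}\tau'$ gives $\tau'=Y'+\cdots$ with integral coefficients. So
$Y$ is an integral series in $\tau'$, and $b_s=2|r|+m$ works. Finally, $t$ and
$dt$ have $O(g+1)$ zeros and poles, counted with multiplicity.
\end{proof}

We also need a standard consequence of the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:agree}
Give the elements of a finite set $S$ positive weights with sum $W$. For each
$s\in S$ take a list of at most $l$ disjoint subsets of $K^*$. Suppose that
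each of $8l$ elements of $K^*$ lies in a listed set for a collection of $s$ of
weight at least $W/2$. Then some two of them lie in a common listed set for a
collection of $s$ of weight at least $W/(8l)$.
\end{lemma}

\begin{proof}
With $m=8l$, the total weight of agreements between ordered pairs is at least
$m^2W/(4l)$. The diagonal contributes at most $mW=m^2W/(8l)$.
\end{proof}

The proof of Theorem~\ref{thm:asym} turns on one kind of structure, which we
call a confined pair. Roughly, it consists of two sets whose elements have
their zeros and poles in a common set $S$, and have only boundedly many
expansions at each place of $S$. When the genus is comparable to $|S|$ this
happens naturally, on curves with many points over a fixed finite field. Such
curves are the source of the examples in \cite{BSSZ}.

Section~\ref{sec:confined} shows that when the genus is $o(|S|)$, a confined
pair cannot have many multiplicative coincidences. Section~\ref{sec:finding}
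shows that a counterexample to Theorem~\ref{thm:asym} yields a confined pair
that does have them, and then deduces the results of the introduction.

\section{Confined pairs}\label{sec:confined}

A pair of finite sets $G_1,G_2\subset K^*$ is \emph{confined} if there is a
finite set of places $S$, with $g+1=o(|S|)$, for which the following hold.
\begin{enumerate}
\item[(C1)] Each $x\in G_1\cup G_2$ has all its zeros and poles in $S$, and
$\sum_s|v_s(x)|\ll|S|$.
\item[(C2)] For each $s\in S$ there is a list of $O(1)$ cosets of $U_s^1$, and
each $x\in G_1\cup G_2$ lies in a listed coset for at least $9|S|/10$ places.
\item[(C3)] For each fixed $R$ there are integers $e_s\geq1$, with
$\sum_{s\in S}e_s\geq R|S|$, such that the image of
$\langle G_1\cup G_2\rangle$ in each $K^*/U_s^{e_s}$ has $O_R(1)$ generators.
\end{enumerate}
Let $\mu_i$ be a measure on $G_i$ of mass at most $1$, and put
$\mu=\mu_1\times\mu_2$. A set $\cD\subset G_1\times G_2$ is \emph{collapsing}
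if $\mu(\cD)\gg1$, but every subset of $\cD$ on which multiplication is
injective has measure $o(1)$. Any subset of a collapsing set with measure
$\gg1$ is again collapsing.

\begin{proposition}\label{prop:confined}
A confined pair has no collapsing set.
\end{proposition}

The proof needs three lemmas. The first makes each product $x$ algebraic over
its logarithmic derivatives. This will let us rescale $x$ so that it has
boundedly many expansions at every place of $S$. The second shows that the
rescaled products span a large space over $K^P$. The third shows that these
two properties are incompatible.

\begin{lemma}\label{lem:interp}
Let $G_1,G_2$ be confined. There are fixed integers $M$ and $w_0$, an
effective divisor $\fX$ of degree $O(|S|)$, and a partition of $G_1G_2$ into
$O(1)$ pieces, with the following property. On each piece there is an identity
\begin{equation}\label{eq:relation}
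\sum_{b=0}^mf_b(x)x^b=0,\qquad 1\leq m<M,
\end{equation}
where the $f_b$ are polynomials in the $u_j$ of weight at most $w_0$ with
coefficients in $L(\fX)$, and $f_m$ vanishes nowhere on the piece.
\end{lemma}

\begin{proof}
Multiplying the lists in (C2) gives a fixed integer $\kappa$ and lists of at
most $\kappa$ cosets, such that each $x\in G_1G_2$ has
$\sum_s|v_s(x)|\leq\kappa|S|$ and is listed at $4|S|/5$ or more places. Discard
the lists at bad places, and all cosets whose valuation exceeds $10\kappa$ in
absolute value. Each $x$ is still listed at $|S|/2$ or more places. Put
\[\Lambda=4\kappa+12,\qquad M=\lceil\kappa e^{\Lambda+1}\rceil,\qquad
N=10\kappa M,\]
and let $\fX$ be $5N|S|$ times a good place outside $S$.

Let $X\subset G_1G_2$ be non-empty. Let $\mathcal{A}_w$ be the $K$-space of
functions $X\to K$ given by polynomials in the $u_j$ of weight at most $w$.
Let $d(w)$ be its dimension, with $d(w)=0$ for $w<0$. Counting partitions gives
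$1\leq d(w)\leq e^{O(\sqrt w)}$ for $w\geq0$. So $d(w)e^{-w/N}$ attains its
maximum at some $w\leq w_0$, where $w_0$ is fixed. For this $w$ and every
integer $I$,
\begin{equation}\label{eq:growth}
\sum_{i<I}d(w+i)\leq Ne^{I/N}d(w).
\end{equation}

Take a good place $s$ and an integer $\nu$, and put $T=t-t(s)$. Expand each
$x\in X$ with $v_s(x)=\nu$ as
\[x=cT^\nu(1+a_1T+a_2T^2+\cdots),\]
and give $a_j$ weight $j$. On these $x$, the polynomials over $k$ in the $a_j$
of weight at most $y$ span a space of functions of dimension at most $d(y)$.
Indeed, $a_j$ is the value at $s$ of $u_j(T^{-\nu}x)$, and this function lies
in $\mathcal{A}_j$ by multiplicativity. A linear dependence over $K$ between
functions with values regular at $s$ can be normalised and evaluated at $s$,
which gives a dependence over $k$.

Moreover
\[u_j(x)=T^{-j}\,\frac{\sum_{i\geq0}\binom{\nu+i}{j}a_iT^i}{\sum_{i\geq0}a_iT^i},
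\qquad a_0=1.\]
So if $f$ has weight at most $w$ and coefficients regular at $s$, then the
coefficient of $T^i$ in $f(x)$ is a polynomial in the $a_j$ of weight at most
$w+i$. If $c$ is also prescribed, then the coefficient of $T^i$ in $f(x)x^b$
has weight at most $w+i-b\nu$.

Choose a basis of $\mathcal{A}_w$ consisting of monomials. Let
$f_0,\ldots,f_{M-1}$ be unknown combinations of them with coefficients in
$L(\fX)$, and put $\Phi(x)=\sum_bf_b(x)x^b$. By Riemann--Roch the unknowns form
a $k$-space of dimension greater than $4MN|S|d(w)$. At each good $s\in S$ we
impose two sets of linear conditions.
\begin{enumerate}
\item[(i)] For all $b$ and $\nu$, and all $x\in X$ with $v_s(x)=\nu$, we
require $v_s(f_b(x))\geq-N|\nu|$. By \eqref{eq:growth} this takes at most
$MNd(w)\sum_\nu e^{-|\nu|}\leq3MNd(w)$ conditions.
\item[(ii)] For all $x\in X$ in a listed coset, we require
$v_s(\Phi(x))\geq\Lambda N$. Here $|b\nu|\leq N$, so this takes at most
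$\kappa Ne^{\Lambda+1}d(w)\leq MNd(w)$ conditions.
\end{enumerate}
There is therefore a non-zero solution.

If $\Phi(x)\neq0$ for some $x\in X$ then, using Lemma~\ref{lem:deriv} at the
bad places,
\[0=\sum_sv_s(\Phi(x))\geq\tfrac12\Lambda N|S|-(N+M)\kappa|S|-5N|S|-O(g+1)
\geq N|S|-o(|S|).\]
This is impossible, so $\Phi$ vanishes on $X$.

Let $m$ be largest with $f_m\neq0$ in $\mathcal{A}_w$. Then $m\geq1$, and we
take $\{x\in X:f_m(x)\neq0\}$ as a piece. Removing it from $X$ lowers
$d(w_0)$. Starting from $X=G_1G_2$, we exhaust the set in $O(1)$ steps.
\end{proof}

\begin{lemma}\label{lem:span}
Let $\cD\subset G_1\times G_2$ be collapsing, and let $P_0$ be a fixed power of
$p$ such that each coset of $(K^*)^{P_0}$ contains $O(1)$ elements of $G_2$.
Let $f$ be a polynomial over $K$ in the $u_j$, of weight less than $P_0$, with
$f(x_1x_2)\neq0$ on $\cD$. Put $\phi(x)=xf(x)$. Then for each fixed power
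$P_1\geq P_0$ of $p$, the set $\{\phi(x_1x_2):(x_1,x_2)\in\cD\}$ spans a space
of dimension at least $P_1/P_0$ over $K^{P_1}$.
\end{lemma}

\begin{proof}
We work in the ultraproduct $\bK$ of the fields $K$. The limits of the measures
are finitely additive measures on internal sets. For a fixed power $P$ of $p$,
the basis $1,\ldots,t^{P-1}$ identifies $\bK$ with affine $P$-space over
$\bK^P$. We call the resulting Zariski topology that of \emph{level} $P$. Its
closed sets are internal, and lower levels give coarser topologies. At any
level $P\geq P_0$, the map $\phi$ is a rational map that is defined on all of
$\bK^*$ and is homogeneous of degree one.

\emph{Step 1: generic points.} By Noetherianity, choose a minimal pair of sets
$Z_1,Z_2\subset\bK^*$, closed at level $P_1$, such that
$\cD'=\cD\cap(Z_1\times Z_2)$ has positive measure. Both sets are irreducible.

We claim that a polynomial $H$ which is not identically zero on $Z_1\times Z_2$
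vanishes only on a null subset of $\cD'$. The $x_1$ with $H(x_1,\cdot)=0$ on
$Z_2$ form a proper closed subset of $Z_1$, which contributes a null set by
minimality. Given $\eta>0$, take a proper closed $Z'\subset Z_2$ whose measure
is within $\eta$ of the supremum over all such sets. It too contributes a null
set. By irreducibility, every other proper closed subset of $Z_2$ has measure
at most $\eta$ outside $Z'$. Summing over $x_1$ proves the claim.

Let $T_P$ be the span of $\phi(Z_1Z_2)$ over $\bK^P$. By the claim, $T_{P_1}$
is spanned by the values coming from $\cD'$. Also $T_{P_0}\neq0$. So it
suffices to prove that $T_P=T_{P/p}$ whenever $P_0<P\leq P_1$. Equivalently, we
must show that $T_P$ is stable under multiplication by $t^{P/p}$.

\emph{Step 2: tangent spaces.} Work at level $P$ and put $\bL=\bK^P$. The cones
$\bL^*Z_i$ are irreducible. Let $F_i$ be their function fields over $\bL$, and
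let $F$ be the function field of their product. The $\bK$-valued polynomial
functions on this product form a domain. Hence $\bK\otimes_{\bL}F=F(t)$ is a
field, and it is purely inseparable of degree $P$ over $F$. Let
$\bx_1,\bx_2\in F(t)$ be the generic points of the cones, and put
$\bx=\bx_1\bx_2$.

Each $\bL$-derivation $\delta$ of $F$ acts on $F(t)$, killing $\bK$. Put
$\lambda(\delta)=\delta\bx/\bx$. The space of these derivations is a direct sum
$\mathrm{Der}_1\oplus\mathrm{Der}_2$, where $\mathrm{Der}_i$ is spanned over
$F$ by the derivations of $F_i$. The map $\lambda$ is injective on
$\mathrm{Der}_i$, and its image $X_i$ has a basis in $\bK\otimes_{\bL}F_i$. We
claim that
\begin{equation}\label{eq:nonscalar}
X_1\cap X_2\not\subset F.
\end{equation}

Suppose not. Then $\dim\ker\lambda\leq1$, so $F$ has transcendence degree at
most one over the field $F_0$ generated over $\bL$ by the coordinates of $\bx$.
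Let $y$ be a ratio of two coordinates of $\bx_2$. The automorphisms
$(\bx_1,\bx_2)\mapsto(c^{-1}\bx_1,c\bx_2)$, for $c\in\bL^*$, fix $F_0(y)$ and
have an infinite orbit. So $F$ is transcendental over $F_0(y)$, and $y$ is
algebraic over $F_0$.

By scaling $\bx_1$, we may take the coefficients of the equation for $y$ to be
homogeneous polynomials in $\bx$. Its leading coefficient is then not
identically zero on $Z_1\times Z_2$. By Step~1, outside a null subset of $\cD'$
the product $x_1x_2$ determines the coset $x_2\bL^*$ up to $O(1)$
possibilities. By hypothesis it then determines $x_2$ up to $O(1)$
possibilities. So multiplication is injective on a subset of $\cD$ of positive
measure. This contradiction proves \eqref{eq:nonscalar}.

\emph{Step 3: a flow.} Put $X=X_1+X_2$ and
\[\mathfrak{n}=\{\xi\in X:\delta'\xi\in X\text{ for every derivation }\delta'\}.\]
This is an $F$-subspace. It contains $X_1\cap X_2$, because $\mathrm{Der}_1$
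preserves $X_2$ and $\mathrm{Der}_2$ preserves $X_1$.

Suppose that $\lambda(\delta)\in\mathfrak{n}$. The identity
\[\delta\lambda(\delta')=\delta'\lambda(\delta)+\lambda([\delta,\delta'])\]
shows that $\delta X\subset X$. For $\xi\in\mathfrak{n}$ we then have
$\delta'\delta\xi=\delta\delta'\xi+[\delta',\delta]\xi\in X$, so
$\delta\mathfrak{n}\subset\mathfrak{n}$. Take the reduced echelon basis of
$\mathfrak{n}$ with respect to $1,\ldots,t^{P-1}$. Applying $\delta$ to a basis
vector gives an element of $\mathfrak{n}$ that vanishes in every pivot
position. So $\delta$ kills the basis.

By \eqref{eq:nonscalar} some basis vector $\xi$ lies outside $F$. Choose
$\delta$ with $\lambda(\delta)=\xi$. Then $\delta\xi=0$, and so
$\delta^a\bx=\xi^a\bx$ for all $a$. Let $a$ be the power of $p$ for which
$\zeta=\xi^a$ satisfies $\zeta\notin F$ and $\zeta^p\in F$. The subfields
between $F$ and $F(t)$ form a chain, so $F(\zeta)=F(t^{P/p})$.

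Now $\delta_1=\delta^a$ is a derivation with $\delta_1\bx=\zeta\bx$ and
$\delta_1\zeta=0$. For $j<P_0\leq P/p$, the $F$-linear extension of $D_j$
commutes with $\delta_1$ and with multiplication by $\zeta$. Hence
$\delta_1u_j(\bx)=0$, and
\[\delta_1^b\phi(\bx)=\zeta^b\phi(\bx)\qquad(b\geq0).\]
The space $T_P\otimes_{\bL}F$ contains $\phi(\bx)$ and is stable under
$\delta_1$. It therefore contains $F(\zeta)\phi(\bx)$, and in particular
$t^{P/p}\phi(\bx)$. Specialising gives $t^{P/p}T_P\subset T_P$.
\end{proof}

\begin{lemma}\label{lem:frob}
Let $\fF$ and $E\neq0$ be effective divisors with $\deg E\geq2\deg\fF$. Let
$W\subset L(\fF)$, and suppose that for each $s$ in the support of $E$ the set
$W$ meets at most $\rho$ cosets of $\{x:v_s(x)\geq E_s-\fF_s\}$. Let $P_0$ and
$Q\geq4P_0$ be powers of $p$. If $W$ spans a space of dimension at least
$P/P_0$ over $K^P$ for each $P\in\{Q,Q^2,\ldots,Q^J\}$, then
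\[\frac{J}{4P_0}\leq\rho+\frac{2Q^Jg}{\deg E}.\]
\end{lemma}

\begin{proof}
Put $M=Q^J$ and $M_j=M/Q^j$ for $0\leq j<J$. Let $\mathcal{W}$ be the span over
$K^M$ of the vectors
\[\widehat w=(w,w^Q,\ldots,w^{Q^{J-1}})\qquad(w\in W),\]
and choose a basis $\widehat w_1,\ldots,\widehat w_r$. Let $\mathcal{W}_j$ be
the space of $j$-th coordinates of those vectors in $\mathcal{W}$ whose later
coordinates all vanish. Its dimension $r_j$ is at most $M_j$, and
$r=\sum_jr_j\leq2M$. The projection of the whole of $\mathcal{W}$ to the $j$-th
coordinate has dimension at least $M_j/P_0$. Hence
\begin{equation}\label{eq:rj}
r_j\geq\frac{M_j}{P_0}-\sum_{i>j}M_i\geq\frac{M_j}{2P_0}.
\end{equation}

Let $\fX$ be a divisor of large degree $\Delta$, with support disjoint from
that of $E$. Consider the vectors $\sum_ic_i^M\widehat w_i$ with
$c_i\in L(\fX)$. For each $s$ in the support of $E$ and each of the $\rho$
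cosets, require that the sum of those $c_i$ with $w_i$ in that coset vanishes
to order $E_s$ at $s$. The vectors that remain form a $k$-space of dimension at
least
\[r(\Delta+1-g)-\rho\deg E.\]
The $j$-th coordinate of such a vector is the $Q^j$-th power of
\[\sum_ic_i^{M_j}w_i\in L(M_j\fX+\fF-E).\]

The $Q^j$-th roots of the elements of $\mathcal{W}_j$ form a space of dimension
$r_j$ over $K^{M_j}$. At any one place, their valuations lie in at most $r_j$
residue classes modulo $M_j$. Counting the possible valuations there shows that
this space meets $L(M_j\fX+\fF-E)$ in $k$-dimension at most
$r_j(\Delta+1-\deg E/(2M_j))$. Filtering by the last non-zero coordinate, we
obtain
\[r(\Delta+1-g)-\rho\deg E\leq r(\Delta+1)-\frac{\deg E}{2}\sum_j\frac{r_j}{M_j}.\]
Now apply \eqref{eq:rj}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:confined}]
Suppose that $\cD$ is collapsing. After shrinking it, we may assume that all
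its products lie in one piece $X_0$ of Lemma~\ref{lem:interp}. Put
$\phi(x)=xf_m(x)$ and $W=\phi(X_0)$.

By (C2) and Lemma~\ref{lem:agree}, any sufficiently large fixed number of
distinct elements of $G_2$ includes two whose ratio lies in $U_s^1$ for
$\gg|S|$ places. If that ratio is $y^{P_0}$, then $y-1\neq0$ has $\gg|S|$
zeros, while by (C1) it has $O(|S|/P_0)$ poles. So for a large fixed power
$P_0>w_0$ of $p$, each coset of $(K^*)^{P_0}$ contains $O(1)$ elements of
$G_2$. By Lemma~\ref{lem:span}, $W$ spans a space of dimension at least $P/P_0$
over $K^P$, for every fixed power $P\geq P_0$ of $p$.

Let $\fF=\fX+w_0\sum b_ss$, where the sum is over $S$ and the bad places. We
may assume $w_0\geq1$, so that $|S|\leq\deg\fF\ll|S|$. By
Lemma~\ref{lem:deriv}, each $f_b(x)$ lies in $L(\fF)$. Let $T$ be a local
parameter at a place $s$, and put $\tilde f_b=T^{\fF_s}f_b(x)$. By
\eqref{eq:relation}, $T^{\fF_s}\phi(x)$ is a root of
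\begin{equation}\label{eq:monic}
Y^m+\sum_{b<m}\tilde f_b\tilde f_m^{\,m-1-b}Y^b,
\end{equation}
whose coefficients are regular at $s$. It follows that $W\subset L(\fF)$.

Apply (C3) with a fixed $R\geq2M\deg\fF/|S|$. For $s\in S$, the image of
$\langle G_1\cup G_2\rangle$ in $K^*/(K^*)^{P_0}U_s^{e_s}$ has $O(1)$
generators and exponent dividing $P_0$. So it has $O(1)$ elements. If $x$ and
$x'$ have the same image, then multiplicativity and Lemma~\ref{lem:deriv} give
\[v_s(u_j(x)-u_j(x'))\geq e_s-jb_s\qquad(j<P_0).\]
Thus, as $x$ varies, there are only $O(1)$ polynomials \eqref{eq:monic} modulo
$T^{e_s}$.

A root modulo $T^{e_s}$ of a monic polynomial of degree $m$ agrees to order at
least $e_s/m$ with one of its $m$ roots in an algebraic closure. So
$T^{\fF_s}\phi(x)$ takes at most $\rho$ values modulo $T^{E_s}$, where $\rho$
is fixed and $E_s=\lceil e_s/M\rceil$. The divisor $E=\sum_{s\in S}E_ss$ has
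degree at least $2\deg\fF$. Lemma~\ref{lem:frob}, with $J=8P_0\rho$ and $Q$
fixed, now gives $2\rho\leq\rho+O(g/|S|)$. This contradicts $g=o(|S|)$.
\end{proof}

\section{Finding confined pairs}\label{sec:finding}

Suppose that Theorem~\ref{thm:asym} fails for some fixed $\epsilon$. Take a
sequence of counterexamples with $c\to0$, and put $n=\log(|A||B||C|)$. The left
side in the theorem is at least $1$, so
\begin{equation}\label{eq:counter}
g+1=o(n),\qquad|A+B|\leq e^{-\epsilon n}|A||B|,\qquad
|AC|\leq e^{-\epsilon n}|A||C|.
\end{equation}
Our aim is to build a confined pair with a collapsing set.

Let $\omega=(a,b,c)$ be uniform on $\Omega=A\times B\times C$. Attach to it the
point $(z,y)=(ac,-b)$ and the line
\[\ell:\quad Y=\gamma Z-(a+b),\qquad\gamma=1/c.\]
The point lies on the line, and together they determine $\omega$. Note that
$a=\gamma z$. By \eqref{eq:counter} there are at most $e^{-\epsilon n}|\Omega|$
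points, and at most that many lines.

We write $H$ for Shannon entropy, $I$ for mutual information, and $H_2$ for the
binary entropy function. All random variables have finite support. The bounds
$x\log(1/x)\leq H_2(x)\leq x\log(e/x)$ show that
\begin{equation}\label{eq:h2}
x\leq1/2\ \text{ and }\ H_2(x)\ll H_2(x')\quad\Longrightarrow\quad x\ll x'.
\end{equation}

We first find an independent multiplier that almost completely hides $a$ once
the point is known.

\begin{lemma}\label{lem:multiplier}
For each fixed $\eta>0$ there is a random $\pi_0\in K^*$, independent of
$\omega$, with $H(\pi_0)\ll_\eta n$ and $I(a;\pi_0a\mid z)\leq\eta n$.
\end{lemma}

\begin{proof}
Let $\sigma_m$ be a product of $m$ fresh independent copies of $z$. Put
\[\Delta(m)=I(a;\sigma_ma)+I(c;\sigma_mc)\in[0,n].\]
Both terms are non-increasing in $m$. Let $Y=(\sigma_ma,\sigma_m'c)$, where
$\sigma_m'$ is an independent copy of $\sigma_m$. Then $I(a,c;Y)=\Delta(m)$,
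while
\[I(z;Y)\geq I(z;\sigma_{2m}z)=I(a;\sigma_{2m}a)+I(c;\sigma_{2m}ac)
\geq\Delta(2m+1).\]
Hence $I(a;\sigma_ma\mid z)\leq I(a,c;Y\mid z)\leq\Delta(m)-\Delta(2m+1)$. This
is at most $\eta n$ for some $m=2^i-1$ with $i\leq1/\eta$.
\end{proof}

An \emph{arrangement} consists of a partition of $\Omega$ into \emph{cells},
together with the following data for each cell:
\begin{itemize}
\item a partition of the cell into \emph{vertices}, on each of which the point
$(z,y)$ is constant;
\item a probability distribution on the support of $\pi_0$.
\end{itemize}
Given a cell, let $\omega$ be uniform on it and let $V$ be the vertex of
$\omega$. Let $\pi$ have the chosen distribution, independently of $\omega$.
The \emph{score} of the cell is
\[H(\omega\mid V)+H(\omega\mid\ell)-\theta H(\omega)-\theta H(\pi)
-10I(a;\pi a\mid V).\]
The score of the arrangement is the average over the cells, weighted by size.
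We take $\eta=\epsilon/400$ in Lemma~\ref{lem:multiplier}, and then a fixed
$\theta>0$ with $\theta(n+H(\pi_0))\leq\epsilon n/40$. By compactness there is
an arrangement of maximal score, and we choose one.

\begin{lemma}\label{lem:cell}
Some cell has $H(\omega\mid\ell)\geq\epsilon n/5$ and
$H(a\mid\pi a,V)\geq\epsilon n/5$.
\end{lemma}

\begin{proof}
Let $m_1(\omega)$ be the logarithm of the number of triples in $\Omega$ with
the same point as $\omega$. Define $m_2(\omega)$ likewise for the line. In any
cell, $H(\omega\mid V)\leq\E m_1$ and $H(\omega\mid\ell)\leq\E m_2$. Call
$\E(m_1+m_2)$ minus the score the \emph{defect} of the cell. It is
non-negative.

The arrangement with one cell, one vertex for each point, and $\pi=\pi_0$ has
defect at most $\epsilon n/20$. So the average defect in our arrangement is at
most $\epsilon n/20$. Also $m_i>\epsilon n/2$ on all but a proportion
$e^{-\epsilon n/2}$ of $\Omega$. Hence some cell has defect at most
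$\epsilon n/10$ and $\E m_i\geq\epsilon n/3$ for both $i$. Since
$H(a\mid\pi a,V)=H(\omega\mid V)-I(a;\pi a\mid V)$, this cell will do.
\end{proof}

From now on we work inside this cell. Maximality has the following
consequences.

\begin{lemma}\label{lem:extremal}
\begin{enumerate}
\item[(a)] If $Y$ is a function of $\omega$ then
$\theta H(Y)\leq H(Y\mid V)+H(Y\mid\ell)$.
\item[(b)] Let $E$ be an event with $\Prob(E)\gg1$. Let $Y$ be a function of
$V$ which on $E$ is also a function of $\ell$. Then $\Prob(E,\,Y=Y_0)\gg1$ for
some value $Y_0$.
\item[(c)] Conditionally on any one vertex, $10I(Y;\pi a)\leq H(Y)$ for every
function $Y$ of $a$.
\item[(d)] Let $\chi:K^*\to\{0,1\}$, let $a_0\in K^*$ be a function of $V$, and
let $\pi'$ be an independent copy of $\pi$. Then
\[\Prob(\chi(\pi)\neq\chi(\pi'))\ll\Prob(\chi(\pi)\neq\chi(\pi a/a_0)).\]
\item[(e)] Let $\psi$ be a homomorphism on $K^*$. Suppose that $\psi(a)$ is a
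function of $V$ on some event $E$ with $\Prob(E)\gg1$. Then
$H(\psi(\pi))\ll1$, and $H(\psi(a))\ll1$ conditionally on any one vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split the cell and its vertices according to $Y$, keeping $\pi$. The
term $I(a;\pi a\mid V)=H(\pi a\mid V)-H(\pi)$ does not increase on average. So
the score of the cell changes by at least
$\theta H(Y)-H(Y\mid V)-H(Y\mid\ell)$, and this cannot be positive.

For (b), apply (a) to the variable that equals $Y$ on $E$ and a new symbol
elsewhere. The right side is at most $2\log2$. So $H(Y\mid E)\ll1$, and some
value has conditional probability $\gg1$.

For (c), split just that vertex according to $Y$. Conditionally on the vertex,
the first term of the score falls by $H(Y)$ and the mutual information falls by
$I(Y;\pi a)$.

Next let $Y$ be a function of $\pi$. Replace $\pi$ by its conditional
distribution given a value of $Y$. Averaged over that value, the score changes
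by
\begin{equation}\label{eq:change}
\theta H(Y)-10I(Y;a\mid\pi a,V).
\end{equation}
Hence $\theta H(Y)\leq10H(Y\mid\pi a,V)$. Taking $Y=\chi(\pi)$, we obtain (d)
from Fano's inequality and \eqref{eq:h2}.

For (e), first split the cell according to $E$, at a cost of at most $2\log2$.
In the new cell $E$, the variable $Y=\psi(\pi)$ is determined by $\pi a$ and
$V$. So \eqref{eq:change} equals $\theta H(Y)$ there, and maximality gives
$\theta\Prob(E)H(\psi(\pi))\leq2\log2$. At any vertex we have
$I(\psi(a);\pi a)\geq H(\psi(a))-H(\psi(\pi))$. Then (c) gives
$9H(\psi(a))\leq10H(\psi(\pi))$.
\end{proof}

We now use the multiplier to rule out rare behaviour. For a place $s$, let
$m_s(V)$ be an integer median of $v_s(a)$ given $V$. Put
\[X_s=v_s(a)-m_s(V)\qquad\text{and}\qquad\Delta_s=\E|X_s|.\]

\begin{lemma}\label{lem:rare}
\begin{enumerate}
\item[(a)] There is a fixed $\delta_0>0$ with the following property. If $\psi$
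is a homomorphism on $K^*$ and $\psi(\pi)$ takes some value with probability at
least $1-\delta_0$, then $\psi(\pi)$ is constant and $\psi(a)$ is constant on
each vertex.
\item[(b)] For each place $s$ there is an integer $n_s$ with
$\E|v_s(\pi)-n_s|\ll\Delta_s$. At every vertex $\E(|X_s|\mid V)\ll\Delta_s$.
Also $\Prob(|X_s|\geq\Delta_s/2)\gg1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on a vertex. Suppose that $E,F\subset K^*$ satisfy
$\Prob(\pi a_1\in F)\geq0.999$ for every $a_1\in E$, and that
$\beta=\Prob(\pi a\in F)\leq0.51$. Put $\alpha=\Prob(a\in E)$. We claim that
\begin{equation}\label{eq:test}
\alpha\leq\beta^2/4.
\end{equation}
Write the mutual information as an average of relative entropies and keep only
the term $a\in E$. This gives
\[I(1_{a\in E};\pi a)\geq\alpha\bigl(0.999\log(1/\beta)-H_2(0.001)\bigr).\]
By Lemma~\ref{lem:extremal}(c) the left side is at most
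$\alpha\log(e/\alpha)/10$. So $\alpha\leq3\beta^{9.99}\leq\beta^2/4$.

For (a), let $\psi(\pi)=\psi_0$ with probability $1-\delta$, where
$\delta\leq10^{-3}$. At a vertex, consider an event $\psi(a)\in Z$ of
probability $\alpha\leq1/2$. Taking $F=\psi^{-1}(\psi_0Z)$ in \eqref{eq:test}
gives $\alpha\leq(\delta+\alpha)^2/4$, so $\alpha\leq\delta^2$. As this holds
for every such $Z$, there is $a_0(V)$ with
$\Prob(\psi(a)\neq\psi(a_0)\mid V)\leq\delta^2$. Average
Lemma~\ref{lem:extremal}(d) over uniformly random two-colourings of the
relevant values of $\psi$. We find
\[\delta\leq\Prob(\psi(\pi)\neq\psi(\pi'))\ll\delta^2.\]
So $\delta=0$ if $\delta_0$ is small, and both conclusions follow.

For (b), take $a_0$ with $v_s(a_0)=m_s(V)$. Summing
Lemma~\ref{lem:extremal}(d) over the functions $\chi=1_{v_s\geq j}$ gives
$\E|v_s(\pi)-v_s(\pi')|\ll\Delta_s$, and this provides $n_s$. The other
assertions are trivial if $\Delta_s=0$, so assume otherwise.

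Put $\delta=\Prob(|v_s(\pi)-n_s|>T)\ll\Delta_s/T$, with $T$ so large that
$\delta\leq10^{-3}$. At a given vertex let $G(\tau)=\Prob(X_s>\tau)$, so that
$G(0)\leq1/2$. For $\tau\geq0$, apply \eqref{eq:test} to the events
$X_s>\tau+2T$ and $v_s(\pi a)-n_s-m_s(V)>\tau+T$. This gives
\[G(\tau+2T)\leq(\delta+G(\tau))^2/4\leq\delta^2/2+G(\tau)/4.\]
Hence $G(2jT)\leq2^{-j}+\delta^2$. Take $T=j^3\Delta_s$ and treat $-X_s$ in the
same way. We obtain, at every vertex,
\[\Prob(|X_s|>\tau\Delta_s\mid V)\ll\tau^{-3/2}\qquad(\tau\geq1).\]
This bounds $\E(|X_s|\mid V)$. It also shows that, for a large fixed $\tau$,
the values $|X_s|>\tau\Delta_s$ contribute at most $\Delta_s/4$ to $\E|X_s|$.
So $\Prob(|X_s|\geq\Delta_s/2)\geq1/(4\tau)$.
\end{proof}

The next two lemmas use the lines, and hence the additive structure.

\begin{lemma}\label{lem:vertical}
We have $\max_{z_0}\Prob(z=z_0)=o(1)$.
\end{lemma}

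\begin{proof}
Suppose that $\Prob(z=z_0)\gg1$. Since
$H(z)\geq H(z\mid\ell)=H(\omega\mid\ell)\geq\epsilon n/5$ and $z$ takes at most
$e^n$ values, also $\Prob(z\neq z_0)\gg1$. By Lemma~\ref{lem:extremal}(a),
$H(1_{z=z_0}\mid\ell)\gg1$. So there is a set $\mathcal{L}$ of lines, of
probability $\gg1$, on each of which both $z=z_0$ and $z\neq z_0$ have
conditional probability $\gg1$.

On the event $\{\ell\in\mathcal{L},\,z=z_0\}$, the line determines $y$. By
Lemma~\ref{lem:extremal}(b), the lines of $\mathcal{L}$ through some one point
$(z_0,y_0)$ have probability $\gg1$. When $\ell$ is one of these and
$z\neq z_0$, the vertex determines $\gamma$, and hence $a$.
Lemma~\ref{lem:extremal}(e), with $\psi$ the identity, now gives
$H(a\mid V)\ll1$. This contradicts Lemma~\ref{lem:cell}.
\end{proof}

Let $S$ be the finite set of places with $\Delta_s>0$. For $s\in S$ put
$d_s=\max\{1,\lfloor\Delta_s/4\rfloor\}$, so that $\Delta_s\leq8d_s$. The key
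step is that variation in the valuation at $s$ forces the whole expansion at
$s$ to have bounded entropy.

\begin{lemma}\label{lem:local}
Let $s\in S$ and let $r\geq1$ be a fixed integer. The class of $\pi$ modulo
$U_s^{rd_s}$ has entropy $O_r(1)$. So does the class of $a$, conditionally on
any one vertex.
\end{lemma}

\begin{proof}
Write $v=v_s$ and $d=d_s$. By Lemma~\ref{lem:extremal}(e), it is enough to find
an event of probability $\gg_r1$ on which the vertex determines $\gamma$ modulo
$U_s^{rd}$. A \emph{ball of depth} $\lambda$ will mean a set
$\{x:v(x-x_0)\geq\lambda\}$.

\emph{Step 1: two kinds of line.} Each indicator $1_{v(\gamma)\geq j}$ is a
function of $\ell$. Apply Lemma~\ref{lem:extremal}(a) to it, and bound its
entropy given $V$ by Fano's inequality, using the guess $m_s(V)-v(z)$ for
$v(\gamma)$. Using \eqref{eq:h2} and summing over $j$, we find an integer $j_0$
with
\begin{equation}\label{eq:slopes}
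\E|v(\gamma)-j_0|\ll d.
\end{equation}

Let $\gamma,\gamma'$ be conditionally independent slopes at the same vertex. By
Lemma~\ref{lem:rare}(b) and the definition of a median,
$v(\gamma')-v(\gamma)\geq\Delta_s/2$ with probability $\gg1$. In that case the
interval $[v(\gamma),v(\gamma')]$ contains two consecutive multiples of $d$. By
\eqref{eq:slopes} and the pigeonhole principle, there is an integer
$\alpha=j_0+O(d)$ with
\[\Prob(v(\gamma)\leq\alpha,\ v(\gamma')\geq\alpha+d)\gg1.\]
So there is a fixed $\kappa>0$ and a set of \emph{active} vertices, of
probability at least $\kappa$, at each of which both $v(\gamma)\leq\alpha$ and
$v(\gamma)\geq\alpha+d$ have conditional probability at least $\kappa$.

\emph{Step 2: refining a ball.} Let $\cQ$ be a set of active vertices, of
probability $\gg1$, on which $z$ lies in one ball of depth $\lambda$. We claim
that on some subset of probability $\gg1$, $z$ lies in one ball of depth
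$\lambda+d$ and $y$ lies in one ball of depth $\lambda+\alpha+d$.

Any two points of a line satisfy $y-y'=\gamma(z-z')$. So on the event
$\{V\in\cQ,\,v(\gamma)\geq\alpha+d\}$, the line determines the ball of depth
$\lambda+\alpha+d$ that contains $y$. By Lemma~\ref{lem:extremal}(b), this ball
is constant on some $\cQ'\subset\cQ$ of probability $\gg1$. On the event
$\{V\in\cQ',\,v(\gamma)\leq\alpha\}$, the line then determines the ball of
depth $\lambda+d$ that contains $z$. A second use of
Lemma~\ref{lem:extremal}(b) proves the claim.

\emph{Step 3: lines that leave a ball.} Starting from the active vertices and
all the lines, delete repeatedly as follows. Delete a line if the remaining
vertices have conditional probability less than $\kappa/4$ on it. Delete a
vertex if the deleted lines have conditional probability more than $1/2$ at it.
The incidences lost when lines are deleted have total probability at most
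$\kappa/4$, so the deleted vertices have probability at most $\kappa/2$. The
remaining vertices, which we call the \emph{core}, have probability at least
$\kappa/2$.

Let $\eta_0<\kappa/2$ be a small fixed positive number. Let $f(\lambda)$ be the
largest probability of a set of core vertices with $z$ in one ball of depth
$\lambda$. By Lemma~\ref{lem:vertical} there is a least $\lambda$ with
$f(\lambda)<\eta_0$. Applying Step~2 at depth $\lambda-1$ gives
$f(\lambda)\gg_{\eta_0}1$. Take a ball $\mathcal{B}$ attaining $m=f(\lambda)$,
and let $\cQ$ be the set of core vertices with $z\in\mathcal{B}$.

Let $E$ be the event that $V\in\cQ$ and $\Prob(\cQ\mid\ell)\geq\kappa/8$.
Lemma~\ref{lem:extremal}(a) gives
\[\theta\,\Prob(E)\log(1/m)\leq\theta H(1_E)\leq m\log2+m\log(8e/\kappa).\]
We fix $\eta_0$ so small that this forces $\Prob(E)\leq m/4$. Then, with
probability at least $m/4$, we have $V\in\cQ$, the line $\ell$ is undeleted,
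and $\Prob(\cQ\mid\ell)<\kappa/8$. Any such line satisfies
\begin{equation}\label{eq:leave}
\Prob(z\notin\mathcal{B}\mid\ell)\geq\kappa/8.
\end{equation}
By \eqref{eq:slopes} there is a fixed integer $R_0$ with
$\Prob(|v(\gamma)-\alpha|>R_0d)\leq m/8$. Call a line \emph{leaving} if it
satisfies \eqref{eq:leave} and $|v(\gamma)-\alpha|\leq R_0d$. Then there is a
set $\cQ_0\subset\cQ$, of probability at least $m/16$, at each vertex of which
the leaving lines have conditional probability at least $1/16$.

\emph{Step 4: recovering the slope.} Apply Step~2 to $\cQ_0$ a total of
$R=R_0+r$ times. We obtain $\cQ_1\subset\cQ_0$ of probability $\gg_r1$, and
$z_0\in\mathcal{B}$ and $y_0\in K$, such that every point $(z_1,y_1)$ of
$\cQ_1$ satisfies
\[v(z_1-z_0)\geq\lambda+Rd\quad\text{and}\quad
v(y_1-y_0)\geq\lambda+\alpha+Rd.\]
With probability $\gg_r1$, the line $\ell$ is leaving and passes through such a
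point, and $z\notin\mathcal{B}$. On this event $v(z-z_0)<\lambda$ and
\[\frac{y-y_0}{z-z_0}-\gamma=\frac{(y_1-y_0)-\gamma(z_1-z_0)}{z-z_0}.\]
The right side has valuation at least
$Rd+\min\{\alpha,v(\gamma)\}\geq v(\gamma)+rd$. So $\gamma$ is congruent modulo
$U_s^{rd}$ to $(y-y_0)/(z-z_0)$, which depends only on the vertex.
\end{proof}

It remains to remove large multiplicities, which we do by taking $p$-th roots.

\begin{proposition}\label{prop:find}
Under \eqref{eq:counter} there is a confined pair with a collapsing set.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cell} we may condition on a vertex at which
$H(a\mid\pi a)\geq\epsilon n/5$. The variables $\pi$ and $a$ are independent.
By Lemma~\ref{lem:rare}(b), both have constant valuation at each place outside
$S$. Since $a$ is not constant and no two elements of $A$ have ratio in $k$,
the set $S$ is non-empty.

Let $\cD$ be the set of pairs of values $(\pi,a)$ whose conditional
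probability, given their product, is at most $e^{-\epsilon n/10}$. As $a$ takes
at most $e^n$ values, this conditional probability is below $e^{-n-u}$ with
probability at most $e^{-u}$. Hence
\[\epsilon n/5\leq H(a\mid\pi a)\leq\epsilon n/10+n\Prob(\cD)+1,\]
and $\Prob(\cD)\geq\epsilon/11$. A subset of $\cD$ on which multiplication is
injective has probability at most $e^{-\epsilon n/10}$.

Fix $r$, and let $s\in S$. By Lemma~\ref{lem:local} and Markov's inequality,
some $O_r(1)$ classes modulo $U_s^{rd_s}$ contain $\pi$ with probability at
least $1-\delta_0$. Apply Lemma~\ref{lem:rare}(a) to the quotient by the
subgroup that they generate. We find that:
\begin{itemize}
\item[($*$)] the ratios of values of $\pi$ and the ratios of values of $a$ all
lie in one subgroup of $K^*/U_s^{rd_s}$ with $O_r(1)$ generators.
\end{itemize}

Put $D=\sum_{s\in S}d_s$. We next use Lemmas~\ref{lem:rare}(b) and
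\ref{lem:local} with Markov's inequality. They allow us to discard values of
$\pi$ and of $a$, of probability at most $\epsilon/100$ in each case, and to
choose lists of $O(1)$ cosets of $U_s^{d_s}$, so that the following hold.
\begin{itemize}
\item Any two remaining values $x,x'$ of the same variable satisfy
$\sum_s|v_s(x/x')|\ll D$.
\item Each remaining value is listed at a set of places of size at least
$9|S|/10$, on which the $d_s$ sum to at least $9D/10$.
\end{itemize}
The remaining part of $\cD$ has probability $\gg1$.

By Lemma~\ref{lem:agree} there is a fixed $c_1\in(0,1)$ with the following
property. Among any sufficiently large fixed number of remaining values of one
variable, there are two whose ratio $x$ lies in $U_s^{d_s}$ on a set of places
with $\sum d_s\geq c_1D$. Let $Q$ be the largest power of $p$ not exceeding
$\max\{1,c_1D/(|S|+2g)\}$. Since $D\geq|S|$, we have
\begin{equation}\label{eq:scale}
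|S|\leq D/Q\ll|S|+g.
\end{equation}

We claim that $x\in K^Q$. This is clear if $x\in k$. Otherwise write
$x=f^{Q'}$, where $Q'$ is a power of $p$ and $df\neq0$. The differential $df/f$
is regular outside $S$ and has at most simple poles. It has order at least
$d_s/Q'-1$ wherever $x\in U_s^{d_s}$. Hence $2g-2\geq c_1D/Q'-|S|$, and so
$Q'\geq Q$, as claimed.

The remaining values of each variable therefore lie in $O(1)$ cosets of
$(K^*)^Q$. Choose one coset for each variable, so that the corresponding part
of $\cD$ still has probability $\gg1$. In each coset, divide the remaining
values by one of their number and take $Q$-th roots. Call the resulting sets
$G_1$ and $G_2$, and give them the measures inherited from $\pi$ and $a$. The
image $\cD_1$ of this part of $\cD$ is collapsing.

We check that the pair is confined. Its elements have their zeros and poles in
$S$, with $\sum_s|v_s(x)|\ll|S|+g$ by \eqref{eq:scale}. Condition (C2) is
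inherited from the lists. For (C3) take $e_s=\lceil Rd_s/Q\rceil$, where we may
assume that $R$ is an integer. Then $\sum_se_s\geq R|S|$ by \eqref{eq:scale}.
Raising to the $Q$-th power embeds $K^*/U_s^{e_s}$ in $K^*/U_s^{Rd_s}$. So (C3)
follows from ($*$), since a subgroup of an abelian group needs no more
generators than the group.

Finally, the elements of $G_i$ have at most $e^{O(|S|+g)}$ different divisors.
Distinct elements with the same divisor lie in distinct cosets of every
$U_s^1$, so by (C2) only $O(1)$ elements share a divisor. On the other hand,
each pair in $\cD_1$ has measure at most $e^{-\epsilon n/10}$, so
$|G_1||G_2|\gg e^{\epsilon n/10}$. Thus $n\ll|S|+g$. Since $g+1=o(n)$, we obtain
$g+1=o(|S|)$, and with it (C1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
If the theorem fails then \eqref{eq:counter} holds along a sequence, and
Proposition~\ref{prop:find} contradicts Proposition~\ref{prop:confined}.
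\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $|A|\geq q$. Choose $A'\subset A\setminus\{0\}$, of size
$N\geq|A|/q$, with no two elements having ratio in $\F_q$. Extend the constants
to $k=\overline{\F}_q$. This preserves the genus, and no two elements of $A'$
have ratio in $k$.

Among the sets $jA'$ with $1\leq j<h$, let $B$ minimise $|A'+B|/|B|$. Among the
sets $(A')^{(j)}$ with $1\leq j<h$, let $C$ minimise $|A'C|/|C|$. Then
$|A'||B||C|\leq N^{2h}$. By Theorem~\ref{thm:asym}, with $\epsilon/(2h^2)$ in
place of $\epsilon$, one of the two minima is at least
$c^{g+1}N^{1-\epsilon/h}$, where we may take $c\leq1$. Multiplying the $h-1$
successive ratios gives
\[\max\{|hA'|,|(A')^{(h)}|\}\geq c^{h(g+1)}N^{h-\epsilon}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fg}]
Let $K_0$ be a finite extension of $F=\F_p(t_1,\ldots,t_m)$. Let
$k_0=\F_p(\alpha_1,\beta_1,\ldots,\alpha_m,\beta_m)$ be a rational function
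field, with algebraic closure $k$. Embed $F$ in $k_0(t)$ by
$t_i\mapsto\alpha_i+\beta_it$, and extend this to an embedding of $K_0$ in a
finite extension $K$ of $k(t)$.

The field $k_0(t)$ is purely transcendental over $F$. So the minimal polynomial
over $F$ of any $x\in K_0\cap k$ is also its minimal polynomial over $k_0(t)$,
and has coefficients in $F\cap k_0=\F_p$. Hence $K_0\cap k$ is a finite field.
The preceding proof now applies in $K$, with $q=|K_0\cap k|$.
\end{proof}

\end{document}
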